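\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{obs}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\inj}{\rho_{\mathrm{inj}}}
\newcommand{\ac}{\rho_{\mathrm{ac}}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\one}{\mathbf 1}

\title[Sharp volume estimates for balls]{Sharp volume estimates for balls in metric spaces\\ with curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}

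\begin{document}

\begin{abstract}
We prove a lower bound, with optimal constants, for the volume of balls in locally compact, geodesically complete spaces with curvature bounded above (GCBA-spaces). The radius is restricted only by the injectivity radius. This sharpens the Croke-type estimate of Cavallucci and Sambusetti and removes its convexity assumption. For Riemannian manifolds it proves a conjecture of Berger: a ball of radius at most half the injectivity radius has at least the volume of the round hemisphere of the same radius, with equality only for the hemisphere. The proof combines a monotonicity formula for the chords of a ball with a Santal\'o formula, which we establish for GCBA-spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A space in which short geodesics minimize cannot contain balls of very small volume, whatever its curvature. For Riemannian manifolds this principle goes back to Berger \cite{Be77}, in dimensions $2$ and $3$. Write $\sigma_n$ for the volume of the unit sphere $\Sph^n$ and $\omega_n$ for that of the unit ball of $\R^n$. Berger's isoembolic inequality \cite{Be80} states that a closed $n$-manifold with injectivity radius $\inj$ has volume at least $\sigma_n(\inj/\pi)^n$, and Croke \cite{Cr80} proved the local estimate
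\begin{equation}\label{croke}
\vol B(x,r)\ \ge\ \frac{2^{n-1}\sigma_{n-1}^n}{n^n\,\sigma_n^{n-1}}\; r^n\qquad\text{for } r\le \inj/2 .
\end{equation}

Cavallucci and Sambusetti \cite{CS20} obtained an estimate of this type for \emph{GCBA-spaces}, that is, separable, locally compact, locally geodesically complete spaces which are locally CAT$(\kappa)$ for some $\kappa$. By the work of Lytchak and Nagano \cite{LN19}, such a space is the union of its $k$-dimensional parts $X^k$ and carries the natural measure $\mu_X=\sum_k\Ha^k|_{X^k}$. The main estimate of \cite{CS20} says that, if $X$ is complete, geodesic and of dimension at most $n$, then
\begin{equation}\label{cs}
\mu_X(B(x,r))\ \ge\ (4n)^{-n}\Big(\min_{k\le n}\omega_k\Big)\, r^n\qquad\text{for } r<\min\{1,\ac(X)\}.
\end{equation}
Here $\ac(X)$ is the \emph{almost-convexity radius}, the scale up to which geodesics with a common origin satisfy $d(y_t,z_t)\le 2t\,d(y,z)$. Sharp bounds which depend on $\kappa$, and hold below the CAT$(\kappa)$-radius, are due to Nagano \cite{Na02}.

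In this paper we replace $\ac(X)$ by the \emph{injectivity radius} $\inj(X)$, defined as the supremum of the $\ell$ such that every local geodesic of length at most $\ell$ is minimizing. This is the usual notion for Riemannian manifolds, and one always has $\inj(X)\ge\ac(X)$ (Lemma \ref{ac-inj}). Our first result needs no bound on the dimension and is invariant under scaling. Put
$$V_k(x,r)=\Ha^k\big(B(x,r)\cap X^k\big),\qquad\text{so that}\qquad \mu_X(B(x,r))=\sum_k V_k(x,r).$$

\begin{theorem}[Theorem \ref{main}]\label{A}
Let $X$ be a complete, geodesic \textup{GCBA}-space, not reduced to a point, and let $x\in X$. Then
\begin{align*}
\textup{(a)}&\qquad \sum_{k\ge1}\Big(\frac{2V_k(x,r)}{\sigma_k}\Big)^{1/k}\ge\frac{2r}{\pi}&&\text{for } r\le\inj(X)/2;\\
\textup{(b)}&\qquad \sum_{k\ge1}\Big(\frac{V_k(x,r)}{\sigma_k}\Big)^{1/k}\ge\frac{r}{\pi}&&\text{for } r\le\inj(X).
\end{align*}
\end{theorem}

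\noindent If $X$ is purely $n$-dimensional, (a) compares the ball with the round hemisphere of intrinsic radius $r$, and (b) compares it with the round sphere of diameter $r$. So both inequalities are sharp in every dimension. We also obtain the best constant for an estimate of the form \eqref{cs}.

\begin{theorem}[Theorem \ref{homogeneous}]\label{B}
Let $X$ be as above, with $\dim X\le n$, and let $r\le\inj(X)$. Then, for every $x\in X$,
$$\mu_X(B(x,r))\ \ge\ \sigma_n\,(r/\pi)^n\qquad\text{if } r\le(10n)^{-n},$$
and the constant is optimal. For $r\le1$ one has $\mu_X(B(x,r))\ge\sigma_n(\pi n)^{-n}r^n$.
\end{theorem}

\noindent The second constant is larger than the one in \eqref{cs} by a factor of at least $2(4/\pi)^n$.

\medskip
For Riemannian manifolds, Theorem \ref{A}(a) is a conjecture going back to Berger; see \cite[Conjecture 6.1]{CK03} and \cite[Conjecture 1.1]{CCLW17}. We prove it together with its equality case and its companion for metric spheres.

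\begin{theorem}[Theorem \ref{riemannian}]\label{C}
Let $M$ be a complete, connected Riemannian manifold of dimension $n\ge2$, and let $x\in M$.
\begin{itemize}
\item[(a)] If $r\le\inj(M)/2$, then
$$\vol B(x,r)\ge\frac{\sigma_n}{2}\Big(\frac{2r}{\pi}\Big)^n,\qquad \vol_{n-1}\partial B(x,r)\ge\sigma_{n-1}\Big(\frac{2r}{\pi}\Big)^{n-1}.$$
In each inequality, equality holds if and only if $B(x,r)$ is a round hemisphere.
\item[(b)] If $r\le\inj(M)$, then $\vol B(x,r)\ge\sigma_n(r/\pi)^n$. Equality holds if and only if $M$ is the round sphere of diameter $r$.
\end{itemize}
\end{theorem}

\noindent To our knowledge (a) was open in every dimension. Croke proved the volume bound for metrics of the form $dr^2+f^2(r,\theta)\,d\theta^2$ with $n\ge3$ \cite{Cr83}, and he obtained sharp bounds on average over the centre \cite{Cr84}. For surfaces the best general bound was $\frac{8-\pi}{2}r^2$ \cite{Cr09}; Chambers, Croke, Liokumovich and Wen \cite{CCLW17} reached the conjectured value $\frac8\pi r^2$ for $r$ at most half the convexity radius. In general the constant in (a) is $(n\sigma_n/\pi\sigma_{n-1})^n$ times the one in \eqref{croke}, and the $n$-th root of this factor is asymptotic to $\sqrt{2n/\pi}$. Part (b) contains the isoembolic inequality. Our proof does not use the Berger--Kazdan inequality, on which \cite{Be80} and \eqref{croke} rely.

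\medskip
As in \cite{Be80,Cr80}, we integrate over geodesics by means of Santal\'o's formula. The new idea, explained in Section \ref{sec-chords}, is to order the chords of a ball by their distance from the centre. The chords which come closest must cross all the larger spheres, and Santal\'o's formula limits how steeply they can do so. On the other hand no chord is longer than twice the radius. Comparing the two facts gives a monotone quantity, which links the density at the centre to the volume of the whole ball. Theorem \ref{C} is deduced in Section \ref{sec-riem}.

In a GCBA-space geodesics branch, so there is no geodesic flow on the space of directions. Ballmann and Brin \cite{BB95} constructed a Liouville measure for piecewise smooth complexes, by letting a geodesic choose at random the face in which it continues. In Section \ref{sec-santalo} we carry out this construction with no smooth or polyhedral structure. (For lower curvature bounds, the analogous problem is studied in \cite{KLP21}.)

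\begin{theorem}[Extract from Theorem \ref{santalo-gcba}]\label{D}
Let $X$ be a complete, geodesic \textup{GCBA}-space of dimension $n\ge2$, and let $x\in X$. For almost every $R<\inj(X)/2$ there is a finite measure $\lambda$ on the chords of $B(x,R)$ such that
$$\int\!\!\int_0^{\ell(\gamma)}G(\gamma'(s))\,ds\,d\lambda(\gamma)=\int_{B(x,R)}\int_{\Sigma_yX}G(v)\,dv\,d\Ha^n(y)$$
for every Borel function $G\ge0$ of the directions.
\end{theorem}

\noindent Theorems \ref{A} and \ref{B} are proved in Section \ref{sec-volume}, where we also record their consequences for the total volume and for packing, and say what remains open. The Appendix contains a lemma on mixed derivatives.

\section{Preliminaries on GCBA-spaces}\label{sec-prel}

We write $B(x,r)$, $\overline B(x,r)$ and $S(x,r)$ for open balls, closed balls and spheres, and $d_x=d(x,\cdot)$. Geodesics are minimizing; geodesics and local geodesics have unit speed. We shall use the constants
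$$b_k=\frac{\sigma_k}{\pi^k},\qquad h_k=2^{k-1}b_k=\frac{\sigma_k}{2}\Big(\frac2\pi\Big)^k .$$
The sequence $(b_k)_{k\ge1}$ is decreasing, since $\sigma_{k+1}/\sigma_k\le2$.

In this section $X$ is a complete, geodesic GCBA-space with more than one point. It is proper, and its local geodesics extend to $\R$.

\subsection{Tiny balls and tangent cones}
Let $\Sigma_p=\Sigma_pX$ be the space of directions at $p$, and let $T_p$ be the tangent cone, with vertex $O$. For $\xi\in\Sigma_p$ and $V\in T_p$ we put $\langle\xi,V\rangle=|V|\cos\angle(\xi,V)$. Two geodesics which meet at angle $\pi$ form a local geodesic.

A ball $B(p,\varepsilon)$ is \emph{tiny} if $\overline B(p,10\varepsilon)$ is CAT$(\kappa)$, $\varepsilon\le1$, and $100\varepsilon$ is less than the diameter of the model plane. The radius $\varepsilon$ can be chosen uniformly for $p$ in a compact set. In a tiny ball, local geodesics are geodesics and are determined by their endpoints. The map $\log_p\colon B(p,\varepsilon)\to B(O,\varepsilon)$ is surjective and $2$-Lipschitz, and $|\log_py|=d(p,y)$. Its Lipschitz constant on $B(p,t)$ tends to $1$ as $t\to0$, and the maps $t^{-1}\log_p$ realize the convergence of the rescaled balls to $T_p$. If $z\ne p$ lies in the tiny ball and $\xi$ is the direction of $[p,z]$, the first variation formula reads
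\begin{equation}\label{firstvar}
d(z,y)=d(z,p)-\langle\xi,\log_py\rangle+o(d(p,y)).
\end{equation}
For all this see \cite[Sections 3--5]{LN19} and \cite[Section 2]{CS20}.

\subsection{Dimension and natural measure}
All small balls around $p$ have the same Hausdorff dimension, an integer $\dim(p)=\dim T_p\ge1$. The function $\dim(\cdot)$ is upper semicontinuous, and $X^k=\{\dim=k\}$. We use the following results.

\begin{itemize}
\item[(F1)] The measure $\Ha^k$ is locally finite and locally positive on $X^k$. There is a dense subset $\Reg^k$ of $X^k$ which is open in $X$, is locally biLipschitz to $\R^k$, and contains all the points with $T_p=\R^k$. The set $X^k\setminus\Reg^k$ has locally finite $\Ha^{k-1}$-measure \cite[Theorems 1.2, 1.3, Corollary 11.8]{LN19}.
\item[(F2)] The set of points whose tangent cone does not split off $\R^k$ is a countable union of biLipschitz images of compact subsets of $\R^{k-1}$ \cite[Theorem 1.6]{LN19}.
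\item[(F3)] If $\dim(p)=n$, then $\limsup_{t\to0}t^{-n}\Ha^n(B(p,t))\le\mu_{T_p}(\overline B(O,1))$. If $t_i\to0$ and $t_i^{-1}\log_py_i$ converges to a point of $\Reg^k(T_p)$, then $\dim(y_i)=k$ for large $i$. These are the stability of the natural measure and of regular points \cite[Section 12, Lemma 11.7]{LN19}, applied to the rescaled balls; see also \cite[Section 2.5]{CS20}.
\item[(F4)] If $\dim(p)=n$, there is a $1$-Lipschitz, norm-preserving surjection $T_p\to\R^n$ \cite[Proposition 3.2]{CS20}. Hence the \emph{density} $\theta(p)=\Ha^n(B(O,1))/\omega_n$ is at least $1$.
\item[(F5)] If $\Sigma_p$ does not contain three points at mutual distance $\pi$, it is homeomorphic to a sphere \cite[Theorem 1.5]{LN22}.
\end{itemize}

A \emph{book} is the product of a Euclidean space $\Pi$, its spine, with a union of $N\ge2$ rays glued at their origin. It consists of $N$ half-spaces, its pages. If $\dim(p)=n$ and $T_p$ splits off $\R^{n-1}$, the other factor is a proper, geodesically complete cone of dimension $1$. So in this case $T_p$ is a book.

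\subsection{The injectivity radius}
By continuity, a local geodesic of length exactly $\inj(X)$ is also a geodesic. It follows that
\begin{equation}\label{short}
\text{if } 2R\le\inj(X),\text{ every local geodesic in } B(x,R) \text{ has length at most } 2R.
\end{equation}
Indeed, a subarc of length $2R$ would join two points of the open ball at distance $2R$.

Recall from \cite{CS20} that $\ac(X)$ is the supremum of the $r$ such that any two geodesics $[x,y]$, $[x,z]$ of length at most $r$ satisfy $d(y_t,z_t)\le2t\,d(y,z)$ for all $t\in[0,1]$. Here $y_t,z_t$ divide the geodesics in the ratio $t:(1-t)$. The next fact is essentially contained in \cite[Section 2.2]{CS20}; we include a proof.

\begin{lemma}\label{ac-inj}
One has $\ac(X)\le\inj(X)$.
\end{lemma}

\begin{proof}
Let $\gamma\colon[0,L]\to X$ be a local geodesic with $L<\ac(X)$. Let $t_0$ be the largest number such that $\gamma|_{[0,t_0]}$ is a geodesic, and suppose that $t_0<L$. Choose $\varepsilon>0$ such that $\gamma|_{[t_0-\varepsilon,t_0+\varepsilon]}$ is a geodesic, and put $t=t_0+\varepsilon/4$. Let $c\colon[0,t]\to X$ be a shortest path from $\gamma(0)$ to $\gamma(t)$ with constant speed, and let $D(s)=d(c(s),\gamma(s))$. Almost-convexity at $\gamma(0)$ gives $D(t_0-\varepsilon)\le2D(t_0)$. Almost-convexity at $\gamma(t)$ gives $D(t_0)\le\frac25D(t_0-\varepsilon)$. Hence $D(t_0)=0$, so $c$ has unit speed and $\gamma|_{[0,t]}$ is a geodesic. This contradicts the choice of $t_0$.
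\end{proof}

\section{A monotonicity formula for chords}\label{sec-chords}

In this section $X$ is any metric space and $n\ge2$.

\begin{defin}\label{def-santalo}
A \emph{chord} of $B(x,R)$ is a local geodesic $\gamma\colon[0,\ell(\gamma)]\to X$, with $\ell(\gamma)>0$, whose endpoints lie on $S(x,R)$ and whose other points lie in $B(x,R)$. A \emph{Santal\'o measure} is a finite measure $\lambda$ on the chords such that, for every Borel function $F\ge0$,
\begin{equation}\label{santalo}
\int\!\!\int_0^{\ell(\gamma)}\!F\big(d_x\circ\gamma,|(d_x\circ\gamma)'|\big)\,ds\,d\lambda=\int_{B(x,R)}\int_{\Sph^{n-1}}\!F\big(d_x(y),|v_1|\big)\,dv\,d\Ha^n(y).
\end{equation}
\end{defin}

\begin{theo}\label{core}
Assume that $B(x,R)$ has finite $\Ha^n$-measure and carries a Santal\'o measure, and that its chords have length at most $2R$. Let $\theta>0$ be such that, for each $\theta'<\theta$, one has $(d_x)_*\Ha^n\ge\theta'\sigma_{n-1}t^{n-1}dt$ on some interval $(0,\delta)$. Then
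$$\Ha^n(B(x,R))\ge\theta\,h_nR^n .$$
\end{theo}

We first rewrite \eqref{santalo}. If $E\subset\R$ is a null set, then $(d_x\circ\gamma)'=0$ almost everywhere on $\{d_x\circ\gamma\in E\}$. Taking $F(t,w)=\one_E(t)\,w$, we see that $(d_x)_*\Ha^n$ is absolutely continuous on $[0,R)$. Write
$$(d_x)_*\Ha^n=\sigma_{n-1}f(t)^{n-1}\,dt ,$$
with $f\ge0$ a Borel function. Define
$$u(t,q)=\sqrt{1-q^2/f(t)^2}\quad\text{if } 0\le q<f(t),\qquad u(t,q)=0\quad\text{otherwise}.$$
To a chord $\gamma$ and a time $s$ we associate the two numbers
$$t=d_x(\gamma(s)),\qquad q=f(t)\sqrt{1-(d_x\circ\gamma)'(s)^2}.$$
For a metric $dt^2+f(t)^2g_{\Sph^{n-1}}$ the number $q$ is Clairaut's first integral. In general it is not constant along chords.

Under $dv$, the angle $\phi=\arccos|v_1|$ has distribution $2\sigma_{n-2}\sin^{n-2}\phi\,d\phi$ on $(0,\pi/2)$. For the rest of the section we divide $\lambda$ by $2\sigma_{n-1}\sigma_{n-2}$. After the substitution $q=f(t)\sin\phi$, formula \eqref{santalo} says that the map $(\gamma,s)\mapsto(t,q)$ sends $ds\,d\lambda$ to the measure
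$$\nu=\frac{q^{n-2}}{u(t,q)}\,dq\,dt\qquad\text{on}\quad\Omega=\{0<t<R,\ 0<q<f(t)\}.$$
Moreover $|(d_x\circ\gamma)'|=u(t,q)$ almost everywhere, and
\begin{equation}\label{mass}
\Ha^n(B(x,R))=2\sigma_{n-2}\,\nu(\Omega).
\end{equation}

Let $\underline d(\gamma)\in[0,R)$ be the minimum of $d_x$ on $\gamma$. If $\chi$ is a measurable function on the chords with values in $[0,1]$, the image of $\chi\,ds\,d\lambda$ has the form $\zeta_\chi\,\nu$, with $0\le\zeta_\chi\le1$. The proof of Theorem \ref{core} rests on two lemmas.

\begin{lemma}\label{crossing}
If $\chi$ vanishes on $\{\underline d>a\}$, then for almost every $t\in(a,R)$
$$\int_0^{f(t)}\zeta_\chi(t,q)\,q^{n-2}\,dq\ \ge\ 2\int\chi\,d\lambda .$$
In particular, for each $a>0$, $f$ has a positive essential infimum on $(a,R)$.
\end{lemma}

\begin{proof}
A chord with $\underline d\le a$ crosses every level $t\in(a,R)$ at least twice. Hence, for every Borel set $E\subset(a,R)$,
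$$\int_E\int_0^{f(t)}\zeta_\chi\,q^{n-2}\,dq\,dt=\int\chi\int_0^{\ell(\gamma)}\one_E(d_x\circ\gamma)\,|(d_x\circ\gamma)'|\,ds\,d\lambda\ \ge\ 2|E|\int\chi\,d\lambda .$$
For the last assertion take $\chi=\one_{\{\underline d\le a\}}$. Its integral is positive, because $\Ha^n(B(x,a))>0$.
\end{proof}

\begin{lemma}\label{bathtub}
For every $c>0$ one has $\nu(\{q<c\})\le R\,c^{n-1}/(n-1)$.
\end{lemma}

\begin{proof}
Put $m=c^{n-1}/(2(n-1))$. If the total mass of $\lambda$ is at most $m$, let $a=R$ and $\chi=1$. Otherwise choose $a\in[0,R)$ and $\chi$ such that
$$\chi=1\ \text{ on }\{\underline d<a\},\qquad\chi=0\ \text{ on }\{\underline d>a\},\qquad\int\chi\,d\lambda=m .$$
Write $\zeta=\zeta_\chi$. We claim that, for almost every $t\in(0,R)$,
\begin{equation}\label{fibre}
\int_0^{f(t)}\big(\zeta(t,q)-\one_{\{q<c\}}\big)\frac{q^{n-2}}{u(t,q)}\,dq\ \ge\ 0,
\end{equation}
with equality only if $\zeta(t,\cdot)=\one_{\{q<c\}}$ almost everywhere on $(0,f(t))$.

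For $t<a$ this is clear, since $\zeta(t,\cdot)=1$. For $t>a$, Lemma \ref{crossing} gives
$$\int_0^{f(t)}\zeta\,q^{n-2}\,dq\ge2m=\int_0^cq^{n-2}\,dq .$$
Hence $f(t)\ge c$. If $f(t)=c$, then $\zeta(t,\cdot)=1$ and the claim holds. If $f(t)>c$, we use that $1/u(t,\cdot)$ is strictly increasing, so that
$$\big(\zeta-\one_{\{q<c\}}\big)\Big(\frac1{u(t,q)}-\frac1{u(t,c)}\Big)\ge0 .$$
Integrating against $q^{n-2}dq$ proves the claim. Therefore
$$\nu(\{q<c\})\le\int\zeta\,d\nu=\int\chi\,\ell\,d\lambda\le2Rm .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
For $q,c>0$ define
$$A(q)=\int_0^Ru(t,q)\,dt,\qquad W(c)=\int_0^cA(q)\,q^{n-2}\,dq,$$
$$Q(c)=c^{-n}\int_0^c\big(R-A(q)\big)q^{n-2}\,dq=\frac{R}{(n-1)c}-\frac{W(c)}{c^n}.$$
The function $A$ is continuous, so $W$ and $Q$ are of class $C^1$.

\smallskip\noindent\emph{Step 1: $Q$ is nonincreasing.} For $q<f(t)$ one has
$$\partial_q(q^{n-1}u)=nq^{n-2}u-q^{n-2}/u .$$
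Integrating over $\Omega\cap\{q<c\}$, and over $\Omega$, we obtain
\begin{equation}\label{W}
\nu(\{q<c\})=nW(c)-cW'(c),\qquad\nu(\Omega)=nW(\infty).
\end{equation}
So, by Lemma \ref{bathtub},
\begin{equation}\label{monotone}
Q'(c)=c^{-n-1}\Big(\nu(\{q<c\})-\frac{R\,c^{n-1}}{n-1}\Big)\le0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the limit at $0$.} Put $\vartheta=\theta^{1/(n-1)}$ and fix $0<\vartheta'<\vartheta$. For some $\delta,f_0>0$ we have, almost everywhere, $f(t)\ge\vartheta't$ on $(0,\delta)$ by assumption, and $f\ge f_0$ on $(\delta,R)$ by Lemma \ref{crossing}. Since
$$\int_0^\infty\Big(1-\sqrt{(1-t^{-2})_+}\Big)dt=\frac\pi2,$$
it follows that
$$R-A(q)=\int_0^R(1-u)\,dt\le\frac{\pi q}{2\vartheta'}+\frac{Rq^2}{f_0^2}.$$
Hence $\limsup_{c\to0}Q(c)\le\pi/(2n\vartheta)$. By Step 1, $Q(c)\le\pi/(2n\vartheta)$ for all $c$.

\smallskip\noindent\emph{Step 3: conclusion.} Take $c=2\vartheta R/\pi$. Then
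\begin{equation}\label{final}
W(\infty)\ge W(c)\ge\frac{R\,c^{n-1}}{n-1}-\frac{\pi c^n}{2n\vartheta}=\frac{\pi c^n}{2n(n-1)\vartheta}.
\end{equation}
By \eqref{mass}, \eqref{W} and the identity $\sigma_n=2\pi\sigma_{n-2}/(n-1)$,
$$\Ha^n(B(x,R))=2n\sigma_{n-2}W(\infty)\ge\frac{\sigma_n}{2}\,\frac{c^n}{\vartheta}=\theta\,h_nR^n .\qedhere$$
\end{proof}

\section{Riemannian manifolds and the case of equality}\label{sec-riem}

\begin{theo}\label{riemannian}
Let $M$ be a complete, connected Riemannian manifold of dimension $n\ge2$, and let $x\in M$.
\begin{itemize}
\item[(a)] If $r\le\inj(M)/2$, then $\vol B(x,r)\ge h_nr^n$ and $\vol_{n-1}S(x,r)\ge\sigma_{n-1}(2r/\pi)^{n-1}$. Equality in either inequality holds exactly when $B(x,r)$ is a round hemisphere.
\item[(b)] If $r\le\inj(M)$, then $\vol B(x,r)\ge b_nr^n$. Equality holds exactly when $M$ is the round sphere of diameter $r$.
\end{itemize}
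\end{theo}

\begin{proof}
The round hemisphere and the round sphere clearly give equality.

(a) By scaling assume that $r=\pi/2$. The closed ball is a smooth compact domain. By \eqref{short}, every unit vector based in $B(x,r)$ is tangent to a chord, and chords have length at most $\pi$. Let $\lambda$ be the measure $\langle v,\mathbf n\rangle\,dv\,d\!\vol_{n-1}$ on the inward unit vectors along $S(x,r)$, where $\mathbf n$ is the inner normal. Santal\'o's formula (see \cite{Cr80}) says that the velocity map sends $ds\,d\lambda$ to the Liouville measure of the ball. As $|\nabla d_x|=1$, this implies \eqref{santalo}. Theorem \ref{core} with $\theta=1$ now gives $\vol B(x,r)\ge\sigma_n/2$.

The total mass of $\lambda$ is $\omega_{n-1}\vol_{n-1}S(x,r)$, so
$$\sigma_{n-1}\vol B(x,r)=\int\ell\,d\lambda\le\pi\,\omega_{n-1}\vol_{n-1}S(x,r).$$
Since $\sigma_n=2\pi\omega_{n-1}$, we get $\vol_{n-1}S(x,r)\ge\sigma_{n-1}$. Equality here forces $\vol B(x,r)=\sigma_n/2$.

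Suppose then that $\vol B(x,r)=\sigma_n/2$. We use the notation of Section \ref{sec-chords}; now $f$ is continuous and positive on $(0,\pi/2)$. Equality holds throughout \eqref{final}, with $c=1$. Hence $f\le1$, and $Q$ is constant, equal to $\pi/(2n)$, on $(0,1]$. Thus
\begin{equation}\label{abel}
A(q)=\frac\pi2(1-q)\qquad\text{for } 0<q\le1 .
\end{equation}
By \eqref{monotone}, equality holds in Lemma \ref{bathtub}, and hence in \eqref{fibre}, for each $c\in(0,1]$. This has two consequences.

First, for each such $c$ there is $a$ with $f\le c$ on $(0,a)$ and $f\ge c$ on $(a,\pi/2)$. So $f$ is nondecreasing. The function
$$A(q)=\int\sqrt{(z^2-q^2)_+}\;z^{-1}\,d(f_*dt)(z)$$
determines the measure $f_*dt$, by Abel's inversion formula. The function $\sin t$ also satisfies \eqref{abel}, so $f(t)=\sin t$.

Second, $\zeta_\chi=\one_{\{q<c\}}$ almost everywhere. This means that $\one_{\{q(\gamma,s)<c\}}=\chi(\gamma)$ for almost all $(\gamma,s)$. Letting $c$ range over the rationals, we see that $q$ is constant along almost every chord.

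Consider the smooth function $w=\cos d_x$ on $B(x,r)$. Along a chord one has $w^2+(w')^2=1-q^2$. So $w'(w''+w)=0$ along almost every chord. Therefore $\operatorname{Hess}w(v,v)=-w$ for almost every unit vector $v$, and by continuity $\operatorname{Hess}w=-w\,g$. As in Obata's theorem, this gives $\operatorname{Hess}d_x=\cot(d_x)\,(g-dd_x\otimes dd_x)$. Integrating in polar coordinates, we find $g=dt^2+\sin^2t\;g_{\Sph^{n-1}}$.

\smallskip
(b) Assume that $r=\pi$. For each unit vector $v$ at $x$, the two balls $B(\exp_x(\pm\frac\pi2v),\frac\pi2)$ are disjoint and contained in $B(x,\pi)$. So the inequality follows from (a).

In case of equality all these balls are hemispheres. They cover $B(x,\pi)\setminus\{x\}$, so $B(x,\pi)$ has constant curvature $1$. Hence $\exp_x$ maps the sphere of radius $\pi$ to a single point $x'$. The ball $B(x,\pi)$ is open and closed in the connected set $M\setminus\{x'\}$, so $M=B(x,\pi)\cup\{x'\}$. Thus $M$ has constant curvature $1$ and injectivity radius at least $\pi$, and it is the unit sphere.
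\end{proof}

\section{Santal\'o's formula in GCBA-spaces}\label{sec-santalo}

In this section $X$ is a complete, geodesic GCBA-space. By (F1) and (F2), at $\Ha^n$-almost every point $y$ of $X^n$ one has $\Sigma_y=\Sph^{n-1}$.

\begin{theo}\label{santalo-gcba}
Let $n\ge2$. Assume that the points of $B(x,R_0)$ have dimension at most $n$, and that the local geodesics in $B(x,R_0)$ have bounded length. Then for almost every $R<R_0$ there is a finite measure $\lambda$ on the chords of $B(x,R)$, concentrated on chords contained in $X^n$, such that
\begin{equation}\label{santalo-full}
\int\!\!\int_0^{\ell(\gamma)}G(\gamma'(s))\,ds\,d\lambda(\gamma)=\int_{B(x,R)}\int_{\Sigma_y}G(v)\,dv\,d\Ha^n(y)
\end{equation}
for every Borel function $G\ge0$. Moreover $\lambda$ is a Santal\'o measure.
\end{theo}

We cut the ball along a rectifiable set $Z$ which contains the singularities. We then show that almost no geodesic branches outside $Z$, and that the first return to $Z$ preserves a natural measure. The segments between successive returns are finally assembled into chords.

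We shall often use the inequality
\begin{equation}\label{multiplicity}
\int\#\big(g^{-1}(z)\cap E\big)\,d\Ha^k(z)\le\operatorname{Lip}(g)^k\,\Ha^k(E),
\end{equation}
valid for Lipschitz maps $g$ and Borel sets $E$ \cite[2.10.11]{Fe69}.

\subsection{A cross-section}
Call a set \emph{rectifiable} if it has finite $\Ha^{n-1}$-measure and is, up to an $\Ha^{n-1}$-null set, a countable union of biLipschitz images of compact subsets of $\R^{n-1}$. By (F1) and (F2), the intersection of $X^n\setminus\Reg^n$ with a compact set is rectifiable. Suppose that $\overline B(z,t_0)\subset B(x,R_0)$. Since $\Reg^n$ is locally biLipschitz to $\R^n$, the set $S(z,t)\cap\Reg^n$ is rectifiable for almost every $t<t_0$ \cite[2.10.25, 3.2.15, 3.2.18]{Fe69}.

Fix $R<R_0$ such that $S(x,R)\cap\Reg^n$ is rectifiable, and let $K=X^n\cap\overline B(x,R)$. This set is compact. Choose $\varepsilon<(R_0-R)/10$ such that $B(p,\varepsilon)$ is tiny for all $p\in K$. Cover $K$ by finitely many balls $B(z_i,t_i)$, with $z_i\in K$, $t_i<\varepsilon/2$ and $S(z_i,t_i)\cap\Reg^n$ rectifiable. Put
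$$Z=K\cap\Big((X\setminus\Reg^n)\cup S(x,R)\cup\bigcup_iS(z_i,t_i)\Big),\qquad U=K\setminus Z .$$
The set $Z$ is compact and rectifiable. The set $U$ is open in $X$ and contained in $\Reg^n\cap B(x,R)$. Its boundary lies in $Z$, its components have diameter less than $\varepsilon$, and $\Ha^n(B(x,R)\setminus U)=0$.

The next lemma is an instance of Lytchak's Rademacher theorem \cite{Ly05}; we give a direct proof.

\begin{lemma}\label{diff}
Let $k\in\{n-1,n\}$, let $E\subset\R^k$ be compact, and let $\alpha\colon E\to K$ be biLipschitz. For almost every $e\in E$ there is a linear isomorphism $\varphi$ from $\R^k$ onto a Euclidean factor $\Pi_p$ of $T_p$, where $p=\alpha(e)$, such that
$$d\big(\log_p\alpha(e'),\varphi(e'-e)\big)=o(|e'-e|).$$
If $k=n$ then $T_p=\Pi_p$. If $k=n-1$ then $T_p$ is a book with spine $\Pi_p$.
\end{lemma}

\begin{proof}
Let $\{w_j\}$ be a countable dense subset of $X$. For almost every $e$, the point $e$ is a density point of $E$, all the functions $d_{w_j}\circ\alpha$ are differentiable at $e$, and $T_p$ splits off $\R^k$, by (F2). So $T_p$ is either $\R^n$ or a book with at least three pages, and the second case occurs only if $k=n-1$.

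The maps $z\mapsto t^{-1}\log_p\alpha(e+tz)$ are uniformly Lipschitz, and their domains converge to $\R^k$ as $t\to0$. Let $\varphi\colon\R^k\to T_p$ be the limit of a subsequence. It satisfies $|\varphi(z)|\ge c|z|$ for some $c>0$. If $\xi$ is the direction towards a nearby point $w_j\ne p$, then \eqref{firstvar} shows that $-\langle\xi,\varphi(\cdot)\rangle$ is the differential of $d_{w_j}\circ\alpha$. These directions are dense in $\Sigma_p$. Hence, for every $\xi\in\Sigma_p$, the function $\langle\xi,\varphi(\cdot)\rangle$ is linear and does not depend on the subsequence. The functions $\langle\xi,\cdot\rangle$ separate the points of $T_p$, so $\varphi$ is unique and the whole family converges.

If $T_p=\R^n$, then $\varphi$ is linear and injective, and we let $\Pi_p$ be its image. Suppose that $T_p$ has $N\ge3$ pages, with spine $\Pi$ and unit normals $\xi_1,\dots,\xi_N$. Then
$$\sum_i\langle\xi_i,\varphi(z)\rangle=(2-N)\,d(\varphi(z),\Pi).$$
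This function of $z$ is linear and nonpositive, so it vanishes. Thus $\varphi$ takes values in $\Pi$, and it is linear and injective.
\end{proof}

By Kirchheim's area formula \cite{Ki94}, in the chart $\alpha$ the measure $\Ha^k$ is $|\det\varphi|\,de$. We fix disjoint charts of this kind which cover $U$ and $Z$ up to null sets. Let $U_0\subset U$ and $Z_0\subset Z$ be Borel sets of full measure on which the conclusion of Lemma \ref{diff} holds. We define two measure spaces.

\begin{itemize}
\item $SU$ is the set of directions at points of $U_0$, with the Liouville measure $\mathfrak m=dv\,d\Ha^n$. The flip $v\mapsto-v$ preserves $\mathfrak m$.
\item $\Gamma$ is the set of directions $\xi\in\Sigma_p\setminus\Pi_p$ with $p\in Z_0$. Such a direction is determined by its page and by its orthogonal projection $\eta$, which lies in the open unit ball of $\Pi_p$. We let $\beta$ be the measure $d\eta\,d\Ha^{n-1}(p)$, summed over the pages.
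\end{itemize}

\noindent Labelling each page by the first point $w_j$ whose direction lies in its interior, we may regard $\Gamma$ as a Borel subset of $Z_0\times\R^{n-1}\times\mathbb N$. On each $\Sigma_p$ the measures $d\eta$ and $\Ha^{n-1}$ have the same null sets. If $T_p$ has $N_p$ pages, then \eqref{multiplicity} gives $N_p\,\omega_n\varepsilon^n/2\le2^n\Ha^n(B(p,\varepsilon))$. So $N_p$ is bounded and $\beta$ is finite.

\subsection{Branching of geodesics}
The following lemma is close in spirit to the study of geodesic contraction in CAT$(0)$ manifolds in \cite{Th96}.

\begin{lemma}\label{shadow}
Let $z\in\Reg^n$, let $B=B(z,2\delta)$ be a tiny ball contained in $\Reg^n$, and let $p\in S(z,\delta)$. Then the set $E=\{w\in S(z,\delta):z\in[p,w]\}$ is connected.
\end{lemma}

\begin{proof}
Let $C=\{w\in B:z\in[p,w]\}$, a closed subset of the $n$-manifold $B$. Both $B$ and $B\setminus C$ are contracted to $p$ along geodesics. By Alexander duality \cite[V.9]{Br97},
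$$\check H^1_c(C;\mathbb Z_2)\cong H_{n-1}(B,B\setminus C;\mathbb Z_2)=0 .$$
Suppose that $E$ is the disjoint union of two nonempty closed sets $E_+$ and $E_-$. Define $g\colon C\to(-\delta,\delta)$ by $g(w)=0$ if $d(z,w)<\delta$, and $g(w)=\pm(d(z,w)-\delta)$ if $[z,w]$ meets $E_\pm$. This map is continuous and proper. Two geodesics from $z$, through a point of $E_-$ and a point of $E_+$, form a proper map $j\colon(-2\delta,2\delta)\to C$. The composition $g\circ j$ is a proper monotone surjection of intervals, so it induces an isomorphism on $H^1_c$. This contradicts $\check H^1_c(C;\mathbb Z_2)=0$.
\end{proof}

Call a direction $\xi$ at a point of $K$ \emph{simple} if any two geodesics $[0,\varepsilon)\to X$ with direction $\xi$ agree on some interval $[0,s]$ with $s>0$, and cannot separate at a point of $\Reg^n$.

\begin{lemma}\label{simple}
For every $p\in U_0\cup Z_0$, almost every direction at $p$ is simple.
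\end{lemma}

\begin{proof}
For $0<t<\varepsilon$ let $N(\xi,t)\ge1$ be the cardinality of $\log_p^{-1}(t\xi)$. Geodesics extend and are determined by their endpoints, so $N(\xi,t)$ is nondecreasing in $t$. By \eqref{multiplicity}, for $r\le\varepsilon$,
$$\int_{\Sigma_p}\int_0^rN(\xi,t)\,t^{n-1}\,dt\,d\xi\le\operatorname{Lip}\big(\log_p|_{B(p,r)}\big)^n\,\Ha^n(B(p,r)).$$
Taking $r=\varepsilon$, we see that for almost every $\xi$ the number $N(\xi,t)$ is finite for all $t<\varepsilon$. Now divide by $r^n$ and let $r\to0$. Since $T_p$ is a book, (F3) gives $\int N(\xi,0^+)\,d\xi\le\Ha^{n-1}(\Sigma_p)$. So, for almost every $\xi$, one has $N(\xi,t)=1$ for small $t$.

Let $\xi$ have both properties. Two geodesics with direction $\xi$ agree initially. Suppose that they separate at time $s>0$, at a point $z\in\Reg^n$. Apply Lemma \ref{shadow} with $\delta$ small and with the point of $[p,z]$ at distance $\delta$ from $z$. The set $E$ is connected and has at least two points, so it is infinite. But $E\subset\log_p^{-1}((s+\delta)\xi)$, a contradiction.
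\end{proof}

For a simple direction $\xi$, take a geodesic $\gamma$ with direction $\xi$ and put
$$\tau(\xi)=\sup\{t\ge0:\gamma((0,t))\subset U\}\in[0,\varepsilon).$$
The number $\tau(\xi)$ and the segment $\gamma_\xi=\gamma|_{[0,\tau(\xi)]}$ depend only on $\xi$. If $\tau(\xi)>0$, the segment ends on $Z$. Let $\Gamma_+$ be the set of simple $\xi\in\Gamma$ with $\tau(\xi)>0$.

\subsection{The return map}
Let $P=\{(y,p)\in U\times Z:d(y,p)<\varepsilon\}$. A Borel set $Y\subset P$ can be measured from either end of the segments $[y,p]$:
\begin{align*}
\Lambda_1(Y)&=\int_{SU}\#\{p:(y,p)\in Y,\ [y,p]\text{ has direction }v\}\;d\mathfrak m(y,v),\\
\Lambda_2(Y)&=\int_\Gamma\int_0^\varepsilon\#\{y:(y,p)\in Y,\ \log_py=t\xi\}\;dt\,d\beta(p,\xi).
\end{align*}
The next lemma replaces Liouville's theorem. As in the smooth case, it expresses the symmetry of the mixed second derivatives of the distance.

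\begin{lemma}\label{reciprocity}
One has $\Lambda_1=\Lambda_2$.
\end{lemma}

\begin{proof}
Logarithmic maps are Lipschitz. So both measures vanish on the pairs for which $y$ lies in an $\Ha^n$-null set or $p$ lies in an $\Ha^{n-1}$-null set. We may therefore assume that $Y\subset\alpha(E)\times\alpha'(E')\subset P$, where $\alpha$ and $\alpha'$ are restrictions of our charts of $U$ and $Z$ to compact sets. We may also assume that the diameters of the two images are much smaller than their mutual distance.

Put $D(e,e')=d(\alpha(e),\alpha'(e'))$. Let $y$ move along the geodesic $[\alpha(e_1),\alpha(e_2)]$. By \eqref{firstvar}, the derivative of $d(y,p_1)-d(y,p_2)$ is bounded by the angle at $y$ between $p_1$ and $p_2$. For $p_1,p_2\in\alpha'(E')$ this angle is at most a constant times $d(p_1,p_2)$. Hence
\begin{equation}\label{quadruple}
|D(e_1,e_1')-D(e_2,e_1')-D(e_1,e_2')+D(e_2,e_2')|\le C\,|e_1-e_2|\,|e_1'-e_2'| .
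\end{equation}

Let $y=\alpha(e)\in U_0$ and $p=\alpha'(e')\in Z_0$, and let $\varphi,\varphi'$ be the linear maps of Lemma \ref{diff}. Let $v\in T_y$ be the direction of $[y,p]$, and let $\eta\in\Pi_p$ be the projection of the direction of $[p,y]$. By \eqref{firstvar},
$$\partial_eD=-\langle v,\varphi(\cdot)\rangle,\qquad\partial_{e'}D=-\langle\eta,\varphi'(\cdot)\rangle .$$
For fixed $y$ the vector $v$ is a Lipschitz function of $p$, and for fixed $p$ the vector $\eta$ is a Lipschitz function of $y$. Let $L\colon\Pi_p\to T_y$ be the differential of $p\mapsto v$. By \eqref{quadruple} and Lemma \ref{mixed} in the Appendix, for almost every pair the differential of $y\mapsto\eta$ is the adjoint $L^*$.

Since $|v|=1$, the image of $L$ lies in $v^\perp$, so $L^*v=0$. The Jacobian of $p\mapsto v$ is $J=|\det(L\colon\Pi_p\to v^\perp)|$. The map $y\mapsto(\eta,d(y,p))$ has differential $z\mapsto(L^*z,-\langle v,z\rangle)$, so its Jacobian is also $J$. By the area formula and Fubini's theorem,
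$$\Lambda_1(Y)=\int_YJ\;d\Ha^n(y)\,d\Ha^{n-1}(p)=\Lambda_2(Y).\qedhere$$
\end{proof}

For $\xi\in\Gamma_+$ and $0<t\le\tau(\xi)$, let $\Phi(\xi,t)$ be the direction at $\gamma_\xi(t)$ which points back along $\gamma_\xi$. Put $T\xi=\Phi(\xi,\tau(\xi))$.

\begin{prop}\label{return}
The following hold.
\begin{itemize}
\item[(a)] Up to null sets, $\Phi$ is an isomorphism of measure spaces from the set $\{(\xi,t):\xi\in\Gamma_+,\ 0<t<\tau(\xi)\}$, with the measure $dt\,d\beta$, onto $(SU,\mathfrak m)$.
\item[(b)] Up to null sets, $T$ is an involution of $\Gamma_+$ which preserves $\beta$.
\item[(c)] Almost every $\xi\in\Gamma$ based in the open ball $B(x,R)$ belongs to $\Gamma_+$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $P_0$ be the set of pairs $(y,p)\in P$ with $[y,p]\setminus\{p\}\subset U$. Each simple $v\in SU$ corresponds to exactly one element of $P_0$. A pair $(\xi,t)$ with $\xi$ simple corresponds to exactly one element of $P_0$ if $t<\tau(\xi)$, and to none otherwise. By Lemma \ref{simple}, $(P_0,\Lambda_1)$ and $(P_0,\Lambda_2)$ are thus isomorphic to the two spaces in the statement. Lemma \ref{reciprocity} concludes.

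(b) By (a), the flip of $SU$ corresponds to a measure-preserving involution $(\xi,t)\mapsto(\xi',t')$. Almost everywhere, the direction $-\Phi(\xi,t)$ is simple, and the geodesic it defines follows $\gamma_\xi$ until it reaches $Z$. Hence
$$\xi'=T\xi,\qquad t'=\tau(\xi)-t,\qquad\tau(T\xi)=\tau(\xi).$$
So $T$ is an involution which preserves both the measure $\tau\beta$ and the positive function $\tau$. Therefore it preserves $\beta$.

(c) Let $P_\infty\subset P$ consist of the pairs for which $[y,p]\cap Z$ is infinite. For $y\in U_0$, the map from $Z\cap B(y,\varepsilon)$ to $\Sigma_y$ which sends $p$ to the direction of $[y,p]$ is Lipschitz. Since $\Ha^{n-1}(Z)<\infty$, almost all its fibres are finite, by \eqref{multiplicity}. Thus $\Lambda_1(P_\infty)=0$, and so $\Lambda_2(P_\infty)=0$. Recall also that $\Ha^n(B(x,R)\setminus U)=0$ and that logarithmic maps are Lipschitz.

It follows that, for almost every $\xi$ based in $B(x,R)$, a geodesic $\gamma$ with direction $\xi$ has this property: for almost every small $t$, the point $\gamma(t)$ lies in $U$ and $\gamma([0,t])\cap Z$ is finite. As $K$ is closed, an initial segment of $\gamma$ lies in $K$ and meets $Z$ only at its origin. Hence $\tau(\xi)>0$.
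\end{proof}

\begin{proof}[Proof of Theorem \ref{santalo-gcba}]
We define a Markov chain on $\Gamma_+$, following the rule of Ballmann and Brin. Given $\xi$, let $p$ be the base point of $T\xi$ and $\eta$ its projection to $\Pi_p$. If $p\in S(x,R)$, the next state is $T\xi$. Otherwise the next state has projection $-\eta$ and lies in one of the $N_p-1$ pages not containing $T\xi$, chosen uniformly at random. In this second case it makes angle $\pi$ with $T\xi$. By Proposition \ref{return}(b) and (c), the chain is defined almost everywhere and preserves the finite measure $\beta|_{\Gamma_+}$.

Let $\mathbf P$ be the corresponding finite, shift-invariant measure on sequences $(\xi_i)_{i\in\mathbb Z}$, and let $p_i$ be the base point of $\xi_i$. The segments $\gamma_{\xi_i}$ join into a curve in $K$. This curve is a local geodesic, except at the points $p_i$ which lie on $S(x,R)$. By Poincar\'e recurrence, $\sum\tau(\xi_i)$ diverges in both directions for almost every sequence. Local geodesics in the ball have bounded length, so $p_i\in S(x,R)$ for infinitely many positive and infinitely many negative $i$.

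For a sequence with $p_0\in S(x,R)$, let $N$ be the least positive index with $p_N\in S(x,R)$. The concatenation of $\gamma_{\xi_0},\dots,\gamma_{\xi_{N-1}}$ is a chord contained in $K$. Let $\lambda$ be the image of $\mathbf P|_{\{p_0\in S(x,R)\}}$ under this construction. For $j\ge0$, shift the set $\{p_0\in S(x,R),\ N>j\}$ by $j$ steps. The resulting sets partition the space of sequences up to a null set. Hence the left side of \eqref{santalo-full} equals
$$\int_{\Gamma_+}\int_0^{\tau(\xi)}G(-\Phi(\xi,t))\,dt\,d\beta(\xi)=\int_{SU}G\,d\mathfrak m,$$
by Proposition \ref{return}(a). This proves \eqref{santalo-full}.

Finally, apply Rademacher's theorem and Lemma \ref{diff} in biLipschitz coordinates on $U$. For almost every $y\in U$ we obtain a vector $g_y\in T_y$ with
$$d_x(z)=d_x(y)+\langle g_y,\log_yz\rangle+o(d(y,z)).$$
We have $|g_y|=1$, because $d_x$ is $1$-Lipschitz and decreases at unit rate along a geodesic from $y$ to $x$. Taking $G(v)=F(d_x(y),|\langle g_y,v\rangle|)$ for $v\in\Sigma_y$ gives \eqref{santalo}.
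\end{proof}

\section{Volume of balls in GCBA-spaces}\label{sec-volume}

Again $X$ is a complete, geodesic GCBA-space with more than one point. We start with balls centred at a point of maximal dimension.

\begin{prop}\label{top}
Assume that $\dim(x)=n$ and that no point of $B(x,r)$ has larger dimension.
\begin{itemize}
\item[(a)] If $r\le\inj(X)/2$, then $V_n(x,r)\ge\theta(x)\,h_nr^n\ge h_nr^n$.
\item[(b)] If $r\le\inj(X)$, then $V_n(x,r)\ge b_nr^n$.
\end{itemize}
\end{prop}

\begin{proof}
Here $V_n(x,r)=\Ha^n(B(x,r))$, since $\Ha^n$ vanishes on the parts of lower dimension.

Let $n=1$. The space $\Sigma_x$ consists of $2\theta(x)$ points at mutual distance $\pi$. In case (a), local geodesics of length $r$ in these directions pairwise form geodesics, so $V_1(x,r)\ge2\theta(x)r$. In case (b), take a local geodesic $\gamma$ with $\gamma(0)=x$ and apply (a) to the disjoint balls $B(\gamma(\pm r/2),r/2)$. From now on $n\ge2$.

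(a) By \eqref{short} and Theorem \ref{santalo-gcba}, for almost every $R<r$ the ball $B(x,R)$ carries a Santal\'o measure, and its chords have length at most $2R$. The map $\log_x$ sends each small annulus around $x$ onto the corresponding annulus of $T_x$, and its Lipschitz constant tends to $1$ near $x$. So the last hypothesis of Theorem \ref{core} holds with $\theta=\theta(x)$, which is at least $1$ by (F4). Apply that theorem and let $R\to r$.

(b) Take $R<r/2$ as in Theorem \ref{santalo-gcba}, and $0<\delta<R$. Since $\Ha^n(B(x,\delta))>0$, some chord of $B(x,R)$ contained in $X^n$ meets $B(x,\delta)$. Its length lies between $2R-2\delta$ and $2R$, so it is a geodesic. The balls of radius $R-\delta$ around its endpoints are therefore disjoint, and they are contained in $B(x,r)$. Part (a) applies to both and gives $V_n(x,r)\ge2h_n(R-\delta)^n$. Let $\delta\to0$ and $R\to r/2$.
\end{proof}

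To treat an arbitrary centre we pass through points of increasing dimension, as in the proof of \cite[Theorem 3.1]{CS20}.

\begin{theo}\label{main}
For every $x\in X$ one has
\begin{align*}
\textup{(a)}&\qquad\sum_{k\ge1}\big(V_k(x,r)/h_k\big)^{1/k}\ge r&&\text{if } r\le\inj(X)/2;\\
\textup{(b)}&\qquad\sum_{k\ge1}\big(V_k(x,r)/b_k\big)^{1/k}\ge r&&\text{if } r\le\inj(X).
\end{align*}
\end{theo}

\begin{proof}
Put $x_1=x$ and $r_1=r$. Given $x_i$ and $r_i$, let $k_i=\dim(x_i)$. Let $s_i>0$ be the minimum of $r_i$ and of the distance from $x_i$ to the closed set $\{\dim>k_i\}$. If $s_i=r_i$, stop. Otherwise let $x_{i+1}$ be a nearest point of that set, and put $r_{i+1}=r_i-s_i$.

The integers $k_i$ increase strictly, and the dimension is bounded on the compact ball $\overline B(x,r)$. So the process stops, and $\sum s_i=r$. Each ball $B(x_i,s_i)$ is contained in $B(x,r)$ and satisfies the assumption of Proposition \ref{top}. Hence $V_{k_i}(x,r)\ge h_{k_i}s_i^{k_i}$ in case (a), and $V_{k_i}(x,r)\ge b_{k_i}s_i^{k_i}$ in case (b). Take $k_i$-th roots and sum over $i$.
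\end{proof}

A centre of lower dimension causes a loss in the top-dimensional volume. We recover it by finding three disjoint balls where the proof of Proposition \ref{top}(b) had two. A similar count appears in \cite[Theorem 8.3]{LN22}.

\begin{lemma}\label{tripod}
Let $\dim X=n$ and $x\notin X^n$, and let $p$ be a point of $X^n$ nearest to $x$. Then $\Sigma_p$ contains three points at mutual distance $\pi$.
\end{lemma}

\begin{proof}
Otherwise, by (F5), $T_p$ is homeomorphic to $\R^n$, so $\Reg^n(T_p)$ is dense in $T_p$. Let $\gamma$ be a geodesic from $p$ to $x$, with direction $\xi$. Choose $V\in\Reg^n(T_p)$ with $d(V,\xi)<1/2$, and points $y_t$ with $\log_py_t=tV$. For small $t$ we have $\dim(y_t)=n$ by (F3). On the other hand $y_t\in B(\gamma(t),t)\subset B(x,d(x,p))$, which contradicts the choice of $p$.
\end{proof}

\begin{theo}\label{homogeneous}
Let $\dim X\le n$, $x\in X$ and $r\le\inj(X)$.
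\begin{itemize}
\item[(a)] If $r\le(10n)^{-n}$, then $\mu_X(B(x,r))\ge b_nr^n$. Equality holds for the round $n$-sphere of diameter $r$.
\item[(b)] If $r\le1$, then $\mu_X(B(x,r))\ge b_n(r/n)^n$.
\end{itemize}
\end{theo}

\begin{proof}
(b) By Theorem \ref{main}(b), there is $k\le n$ such that $V_k(x,r)\ge b_k(r/n)^k\ge b_n(r/n)^n$.

(a) Suppose that $\mu_X(B(x,r))<b_nr^n$. By Proposition \ref{top}(b), $x\notin X^n$. For $k<n$ we have $b_k\ge b_n$, so
$$\big(V_k(x,r)/b_k\big)^{1/k}\le r^{n/k}\le r\cdot r^{(n-k)/n}\le r\,(10n)^{-(n-k)}.$$
The sum of these terms over $k<n$ is less than $e:=r/(9n)$. Hence, by Theorem \ref{main}(b), every ball $B(y,e)\subset B(x,r)$ meets $X^n$.

In particular there is a point $p\in X^n$ nearest to $x$, and $d(x,p)<e$. Put $\ell=(r-e)/2$. By Lemma \ref{tripod}, three local geodesics of length $\ell$ issue from $p$ at mutual angles $\pi$. Since $2\ell\le\inj(X)$, their endpoints $y_1,y_2,y_3$ are at mutual distance $2\ell$. So the balls $B(y_i,\ell)$ are disjoint, and they are contained in $B(x,r)$. Choose $z_i\in X^n\cap B(y_i,e)$. Applying Proposition \ref{top}(a) to the balls $B(z_i,\ell-e)\subset B(y_i,\ell)$, we get
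$$\mu_X(B(x,r))\ge3h_n\Big(\frac{r-3e}{2}\Big)^n=\frac32\,b_nr^n\Big(1-\frac1{3n}\Big)^n\ge b_nr^n .$$
This is a contradiction.
\end{proof}

We deduce the isoembolic inequality for GCBA-spaces, and an explicit form of the implication from volume bounds to packing bounds in \cite{CS20}. Recall that $\mathrm{Pack}(Y,r)$ is the maximal cardinality of a $2r$-separated subset of $Y$.

\begin{cor}
Let $\dim X=n$. Then $\Ha^n(X)\ge\sigma_n(\inj(X)/\pi)^n$. Moreover, for all $x\in X$, $R>0$ and $r\le\min\{\inj(X),(10n)^{-n}\}$,
$$\mathrm{Pack}(\overline B(x,R),r)\le\frac{\pi^n}{\sigma_n\,r^n}\;\mu_X(B(x,R+r)).$$
\end{cor}

\begin{proof}
For the first inequality, apply Proposition \ref{top}(b) at a point of $X^n$. For the second, apply Theorem \ref{homogeneous}(a) to the disjoint balls of radius $r$ around the points of a $2r$-separated set.
\end{proof}

\begin{obs}
We point out the limits of these results.
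\begin{itemize}
\item[(1)] The real line shows that Theorem \ref{homogeneous}(a) needs some upper bound on $r$ when $n\ge2$. We do not know whether $(10n)^{-n}$ can be replaced by $1$. By Proposition \ref{top}, no such bound is needed when the centre has dimension $n$.
\item[(2)] We have characterized equality only for Riemannian manifolds. For $\inj/2<r<\inj$ we have not determined the least volume of a ball as a function of both $r$ and $\inj$.
\item[(3)] Our constants are optimal for hypotheses on $\inj$. Under the stronger assumption $r<\ac(X)$, \cite[Corollary 3.4]{CS20} gives $\Ha^n(B(x,r))\ge2^{-n}\omega_nr^n$ for $x\in X^n$. This constant is always smaller than $h_n$, but for large $n$ it is larger than $b_n$.
\end{itemize}
\end{obs}

\appendix
\section{Mixed derivatives}

Derivatives of Lipschitz functions on a compact subset of a Euclidean space are taken relative to that subset, at its density points.

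\begin{lemma}\label{mixed}
Let $E\subset\R^k$ and $E'\subset\R^l$ be compact, and let $D\colon E\times E'\to\R$ be a Lipschitz function satisfying \eqref{quadruple}. Assume that, for almost every $e$, the differential $\partial_eD(e,e')$ exists for all $e'$ and is Lipschitz in $e'$. Assume the same with the two variables exchanged. Then
$$\partial_{e'_j}\partial_{e_i}D=\partial_{e_i}\partial_{e'_j}D\qquad\text{almost everywhere on } E\times E' .$$
\end{lemma}

\begin{proof}
Whitney's extension operator is linear, and it is bounded on the space of bounded Lipschitz functions \cite[Chapter VI, \S2]{St70}. Apply it to $D$ in the first variable and then in the second. By linearity it commutes with taking differences in the other variable. So the extension $\widetilde D$ is Lipschitz on $\R^k\times\R^l$ and satisfies \eqref{quadruple} with a larger constant. Hence its distributional derivatives $H_{ij}=\partial_{e_i}\partial_{e'_j}\widetilde D$ are bounded functions.

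It follows that, for almost every $e$, the function $\partial_{e_i}\widetilde D(e,\cdot)$ agrees almost everywhere with a Lipschitz function whose partial derivatives are $H_{ij}(e,\cdot)$. It also agrees with $\partial_{e_i}D(e,\cdot)$ almost everywhere on $E'$. Two Lipschitz functions have the same derivative at almost every point where they agree. Therefore $\partial_{e'_j}\partial_{e_i}D=H_{ij}$ almost everywhere on $E\times E'$. The same argument applies with the variables exchanged.
\end{proof}

\end{document}
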